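\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb R}
\newcommand\GR{\mathcal G}
\newcommand\cA{\mathcal A}
\newcommand\GL{\operatorname{GL}_q(\RR)}
\newcommand\supp{\operatorname{supp}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\osc{\operatorname{osc}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\begin{document}

\title[Exactness and amenability for foliation groupoids]
{Exactness, amenability and elliptic operators on foliation groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three results about the reduced $C^*$-algebra of an arbitrary
Hausdorff Lie groupoid with discrete isotropy groups. Every closed invariant
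set gives a short exact sequence. Every irreducible representation is weakly
contained in a single regular representation. The reduced algebra equals the
full one only if the groupoid is amenable. The results apply to every smooth
foliation with Hausdorff holonomy groupoid and to every smooth action of a
countable group, exact or not. They give invertibility and Fredholm criteria
for leafwise elliptic operators, and continuity of their spectra, with no
amenability hypothesis. The proof moves vectors from one leaf to another along
random transverse paths whose laws are almost invariant under holonomy.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A pseudodifferential operator on a Lie groupoid $\GR$, as defined by Nistor,
Weinstein and Xu \cite{NWX}, is an invariant family $P=(P_x)$ of operators on
the fibers $\GR_x$ of the domain map. The model case is Connes' calculus along
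the leaves of a foliation \cite{Co82}. One expects the analytic properties of
$P$ to be determined by the individual operators $P_x$. An elliptic family
should be invertible when each of its members is, and $P_x$ should be Fredholm
when the operators on the boundary of the orbit of $x$ are invertible
\cite{CNQ,LMN,NP}.

These expectations rest on two properties of the reduced algebra $C^*_r(\GR)$.
The first, \emph{inner exactness}, is the exactness of
\begin{equation}\label{eq.seq}
0\longrightarrow C^*_r(\GR_U)\longrightarrow C^*_r(\GR)
\longrightarrow C^*_r(\GR_F)\longrightarrow 0
\end{equation}
for every closed invariant set $F$ of units, with complement $U$. The second,
\emph{Exel's property}, says that each irreducible representation is weakly
contained in one of the regular representations $\lambda_x$ on $L^2(\GR_x)$.
A related question is the \emph{weak containment problem}: does
$C^*(\GR)=C^*_r(\GR)$ force $\GR$ to be amenable, as it does for groups by
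Hulanicki's theorem \cite{Hu}?

The general positive results assume amenability or some form of exactness. The
sequence \eqref{eq.seq} is exact if $\GR_F$ is amenable \cite{Re} or if $\GR$
is amenable at infinity \cite{AD}. The invertibility criterion is known for
amenable groupoids \cite{AZ,Ex,NP}. Weak containment implies amenability for
actions of exact groups \cite{BEW,Mats}, for \'etale groupoids that are
strongly amenable at infinity \cite{Kr}, and, by a theorem of B\"onicke, for
inner exact groupoids whose orbit space is $T_0$ (see \cite{AD}). Some
hypothesis is needed. Skandalis, in the appendix to \cite{Re}, found a
non-Hausdorff groupoid for which \eqref{eq.seq} is not exact. Higson,
Lafforgue and Skandalis \cite{HLS} turned such failures into counterexamples to
the Baum--Connes conjecture, both for Hausdorff \'etale groupoids and for
non-Hausdorff holonomy groupoids. Willett \cite{Wi}, and then Alekseev and
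Finn-Sell \cite{AFS}, constructed non-amenable Hausdorff \'etale groupoids with
$C^*(\GR)=C^*_r(\GR)$. Neither the theorems nor the counterexamples decide the
model case, a smooth foliation with Hausdorff holonomy groupoid. We know of no
exactness theorem for general groups or pseudogroups of diffeomorphisms.

This paper settles that case. We show that for \emph{every} Hausdorff Lie
groupoid with discrete isotropy groups,
\begin{itemize}
\item the sequence \eqref{eq.seq} is exact and Exel's property holds
(Theorem~\ref{thm.exact});
\item $C^*(\GR)=C^*_r(\GR)$ if and only if $\GR$ is amenable
(Theorem~\ref{thm.amen}).
\end{itemize}
The class includes the action of any countable group on any manifold, so
smoothness of the action takes the place of exactness of the group. The
expected invertibility and Fredholm criteria follow
(Theorem~\ref{thm.elliptic}). So does the classification of the ideals of the
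reduced algebra of any foliation without holonomy. We also find that the
obstruction to the Baum--Connes conjecture used in \cite{HLS} never occurs for
a smooth foliation with Hausdorff holonomy groupoid. We make no claim about the
conjecture itself, or about exactness of the $C^*$-algebra $C^*_r(\GR)$.

All of this comes from one estimate, Theorem~\ref{thm.main}. It says that a
state of the reduced algebra which lives on a transverse measure class is
dominated by the regular representations of almost all leaves, even on Borel
functions. Such a state is a limit of averages of vector states on nearby
leaves, and we have to move these vectors to leaves that are typical for the
measure. Holonomy along long leafwise paths may distort the transversal without
bound, so we do not move a vector in one piece. At each point of its support we
choose a short random transverse path, in such a way that holonomy almost
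preserves the laws of the paths in total variation. Unique path lifting, which
holds because $\GR$ is Hausdorff, then shows that moving along these paths
loses almost nothing.

Several ingredients are borrowed. Passing to a bundle of frames or metrics to
make holonomy nearly isometric is an idea of Connes \cite{Co86}, and
Lemma~\ref{lem.frames} is the usual proof that $\GL$ is amenable at infinity.
The paths are built by a variant of L\'evy's midpoint construction of Brownian
motion, and their laws are compared by Kakutani's method \cite{Ka}. They are
similar in spirit to Shavgulidze's quasi-invariant measures on diffeomorphism
groups \cite{Sh}. Once Theorem~\ref{thm.main} is available, the deductions
follow arguments familiar from the amenable case \cite{ADR,BBD,Ex,LMN,Re}.

The first section fixes notation and reduces the problems to \'etale groupoids.
The second constructs the random paths; it involves no groupoids. The third
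proves the main estimate. In the fourth section we derive the results on ideals
and amenability, and in the fifth the results on elliptic operators. The last
section gives examples and discusses the hypotheses.

\section{Preliminaries}\label{sec.prelim}

Manifolds are Hausdorff, second countable and without boundary. For a Lie
groupoid $\GR$ with space of units $M$ we denote the domain and range maps by
$d$ and $r$, and we put $\GR_x=d^{-1}(x)$ and $\GR^x=r^{-1}(x)$.

\begin{definition}
A foliation groupoid is a Lie groupoid whose isotropy groups are discrete. In
this paper its space of arrows is always assumed to be Hausdorff.
\end{definition}

The isotropy groups are discrete exactly when the anchor of the Lie algebroid
is injective \cite{CM}. Fix a smooth Haar system. Then $C_c(\GR)$ acts on
$L^2(\GR_x)$ by the \emph{regular representation} $\lambda_x$, and
$C^*_r(\GR)$ is its completion for the norm $\sup_x\|\lambda_x(a)\|$. For
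$b\in C^*_r(\GR)$ the function $x\mapsto\|\lambda_x(b)\|$ is lower
semicontinuous and constant on orbits. Consequently
\begin{equation}\label{eq.closure}
\ker\lambda_x\subset\ker\lambda_y
\quad\text{if $y$ is in the closure of the orbit of $x$.}
\end{equation}
For an open invariant set $U\subset M$, let $I(U)=C^*_r(\GR_U)$ be the closure
of $C_c(d^{-1}(U))$. It is an ideal contained in $\ker\lambda_x$ for every
$x\notin U$. Exactness of \eqref{eq.seq} means that
\begin{equation}\label{eq.ideal}
I(U)=\bigcap_{x\notin U}\ker\lambda_x .
\end{equation}

Let $q$ be the codimension of the orbits. If $q=0$, then $\GR$ is equivalent
to a disjoint union of discrete groups, Theorem~\ref{thm.exact} below is
immediate, and Theorem~\ref{thm.amen} is Hulanicki's theorem. Suppose that
$q\ge1$. Choose countably many transverse $q$-discs that together meet all
orbits. Identify their disjoint union with an open set $T\subset\RR^q$, and let
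$j:T\to M$ be the resulting map. The pull-back
\[
\mathcal H=\{(t,g,t'):\ r(g)=j(t),\ d(g)=j(t')\}
\]
is a Hausdorff \'etale Lie groupoid over $T$, equivalent to $\GR$ \cite{CM}.
The full algebras of $\GR$ and $\mathcal H$ are complementary full corners in
the full algebra of the linking groupoid, and the same holds, compatibly, for
the reduced algebras \cite{MRW,SW}. So $C^*(\GR)=C^*_r(\GR)$ if and only if
$C^*(\mathcal H)=C^*_r(\mathcal H)$. The induced isomorphism between the ideal
lattices of the reduced algebras preserves primitive ideals. It matches $I(U)$
with $I(j^{-1}U)$ and $\ker\lambda_{j(t)}$ with $\ker\lambda_t$, since in each
case both ideals are corners of the corresponding ideal for the linking
groupoid. Amenability, by which we mean topological amenability, is also
invariant under equivalence \cite[Theorem 2.2.17]{ADR}. It therefore suffices
to prove Theorems \ref{thm.exact} and \ref{thm.amen} in the \emph{\'etale
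case}, by which we mean that $\GR$ is a Hausdorff \'etale Lie groupoid over an
open set $T\subset\RR^q$.

For the rest of this section we are in the \'etale case. Then $\lambda_x$ acts
on $\ell^2(\GR_x)$, and
\[
\langle\lambda_x(a)\xi,\xi\rangle
=\sum_{g,g'\in\GR_x}a(g'g^{-1})\,\xi(g)\overline{\xi(g')}.
\]
This makes sense for $a$ in the convolution algebra $B_c(\GR)$ of bounded Borel
functions that vanish outside a compact set.

A \emph{bisection} is an open set $S\subset\GR$ on which $d$ and $r$ are
injective. For $y\in d(S)$ we write $Sy$ for the arrow of $S$ with domain $y$,
and $s(y)=r(Sy)$. Thus $s:d(S)\to r(S)$ is a diffeomorphism. If $r(g)\in d(S)$
we write $Sg=(Sr(g))g$. The matrix $Dg=Ds(d(g))$, where $S$ is any bisection
containing $g$, depends only on $g$, and $D(gh)=Dg\,Dh$.

A probability measure $\mu$ on $T$ is \emph{quasi-invariant} if all the maps
$s$ preserve its null sets. We put
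\[
\|a\|_\mu=\mathop{\mu\text{-}\mathrm{ess\,sup}}_{y\in T}\|\lambda_y(a)\|,
\qquad a\in B_c(\GR).
\]
Let $\mu_\GR$ be the measure $a\mapsto\int\sum_{g\in\GR_y}a(g)\,d\mu(y)$ on
$\GR$, and let $\mu_\GR^{-1}$ be its image under inversion. The derivative
$\Delta=d\mu_\GR^{-1}/d\mu_\GR$ can be chosen to be a homomorphism. The
measured groupoid $(\GR,\mu)$ is \emph{amenable} if there are Borel functions
$f_n\ge0$ on $\GR$ with $\sum_{h\in\GR^y}f_n(h)=1$ for almost all $y$ and
\begin{equation}\label{eq.reiter}
\sum_{h\in\GR^{d(g)}}|f_n(gh)-f_n(h)|\longrightarrow0
\quad\text{for $\mu_\GR$-almost all }g;
\end{equation}
see \cite[\S3.2]{ADR}. We use two results from \cite{ADR}. An \'etale groupoid
is amenable if $(\GR,\mu)$ is amenable for every quasi-invariant $\mu$ (Theorem
3.3.7 there). An amenable groupoid satisfies $C^*(\GR)=C^*_r(\GR)$ (Proposition
6.1.8).

A state $\omega$ of $C^*_r(\GR)$ is given on $C_c(\GR)$ by a complex Radon
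measure. Integration against this measure defines $\omega(a)$ for
$a\in B_c(\GR)$. The restriction of $\omega$ to $C_0(T)$ is a probability
measure, denoted $\nu_\omega$.

The norm of a measure is its total variation. For finite positive measures $m$
and $m'$ with densities $p$ and $p'$ relative to a third measure, $\sqrt{mm'}$
is the measure with density $\sqrt{pp'}$. Its total mass is the \emph{affinity}
$\operatorname{aff}(m,m')$. We have
\begin{equation}\label{eq.aff}
\|\sqrt{mm'}-m\|\le\|m-m'\|,\qquad
\|m-m'\|^2\le8\bigl(1-\operatorname{aff}(m,m')\bigr),
\end{equation}
where the second inequality is for probability measures.

\section{Random paths}\label{sec.paths}

A random path starting at a given point of $\RR^q$ will be chosen in three
steps: first a frame, then an endpoint, and then a path to that endpoint. We
need each step to be almost equivariant under a given diffeomorphism. We begin
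with the frame.

\begin{lemma}\label{lem.frames}
Let $Q\subset\GL$ be compact and let $\eps>0$. There are a compact set
$\cA\subset\GL$ and probability measures $p_h$ on $\cA$, one for each
$h\in\GL$, such that $\|u_*p_h-p_{uh}\|<\eps$ for all $u\in Q$ and all $h$.
Here $u_*$ denotes left translation.
\end{lemma}

\begin{proof}
Write $h=k(h)b(h)$, where $k(h)\in K=\operatorname{O}(q)$ and $b(h)$ is in the
group $H$ of upper triangular matrices with positive diagonal. For $u\in Q$ we
have $uk(h)=k(uh)b$ with $b$ in the compact set $H\cap KQK$. The group $H$ is
solvable, hence amenable. So it carries a compactly supported probability
measure $p$ with $\|b_*p-p\|<\eps$ for all such $b$. Take $p_h=k(h)_*p$ and
$\cA=K\supp p$.
\end{proof}

Next we choose the endpoint. Let $\mu$ be a Borel probability measure on
$\RR^q$, let $\rho>0$, and put $\psi(v)=\max(0,1-|v|)$. For $x\in\RR^q$ and
$A\in\GL$, let $k_{x,A}$ be the probability measure proportional to
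\[
\psi\bigl((\rho A)^{-1}(y-x)\bigr)\,d\mu(y),
\]
provided that this measure is not zero. We omit $\rho$ from the notation. The
pairs $(x,A)$ for which $k_{x,A}$ is defined form an open set containing
$\supp\mu\times\GL$. On that set $k_{x,A}$ is norm continuous.

\begin{lemma}\label{lem.end}
Let $\cA\subset\GL$ be compact. The following hold as $\rho\to0$.

(i) For every bounded Borel function $f$, the function
\[
x\mapsto\sup_{A\in\cA}\int|f(y)-f(x)|\,dk_{x,A}(y)
\]
tends to $0$ in $\mu$-measure.

(ii) Let $s:V\to V'$ be a $C^2$ diffeomorphism of open sets such that
$s_*(\mu|_V)$ is equivalent to $\mu|_{V'}$, and let $L\subset V$ be compact.
Then
\[
x\mapsto\sup_{A\in\cA}\|s_*k_{x,A}-k_{s(x),Ds(x)A}\|
\]
tends to $0$ in $\mu$-measure on $L$.
\end{lemma}

\begin{proof}
Choose $C$ with $\|A^{\pm1}\|\le C/2$ on $\cA$. For $x\in\supp\mu$ and
$w\in L^1(\mu)$ put
\begin{gather*}
\Theta_\rho(x)=\frac{\mu(B(x,C\rho))}{\mu(B(x,\rho/C))},\\
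\osc_\rho w(x)=\frac1{\mu(B(x,\rho/C))}\int_{B(x,C\rho)}|w(y)-w(x)|\,d\mu(y).
\end{gather*}
A ball of radius $C\rho$ is covered by $n=n(C,q)$ Borel sets $Z$ of diameter
less than $\rho/C$, and $\mu(B(x,\rho/C))\ge\mu(Z)$ for $x\in Z$. Hence
\[
\int\Theta_\rho\,d\mu
=\int\!\!\int_{B(y,C\rho)}\frac{d\mu(x)}{\mu(B(x,\rho/C))}\,d\mu(y)\le n .
\]
By the differentiation theorem for Radon measures \cite[Chapter 2]{Mat},
$\osc_\rho w/\Theta_\rho\to0$ almost everywhere. Therefore $\osc_\rho w$ and
$\rho\Theta_\rho$ tend to $0$ in measure.

The function $\psi_0(y)=\psi((\rho A)^{-1}(y-x))$ vanishes outside $B(x,C\rho)$
and is at least $1/2$ on $B(x,\rho/C)$. So the supremum in (i) is at most
$2\osc_\rho f(x)$.

For (ii), let $w$ be the density of $(s^{-1})_*(\mu|_{V'})$ with respect to
$\mu$. It is positive almost everywhere on $V$. For small $\rho$, the measure
$(s^{-1})_*k_{s(x),Ds(x)A}$ is the normalization of $\psi_1w\mu$, where
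\[
\psi_1(y)=\psi\bigl((\rho Ds(x)A)^{-1}(s(y)-s(x))\bigr).
\]
By Taylor's formula for $s$ and $s^{-1}$, the function $\psi_1$ vanishes
outside $B(x,C\rho)$ and $|\psi_1-\psi_0|\le C'\rho$. This holds for small
$\rho$, uniformly in $x\in L$ and $A\in\cA$. Thus
\[
\|\psi_1w\mu-w(x)\psi_0\mu\|\le
\int_{B(x,C\rho)}|w-w(x)|\,d\mu+C'\rho\,w(x)\,\mu(B(x,C\rho)),
\]
while $\|w(x)\psi_0\mu\|\ge\frac12w(x)\mu(B(x,\rho/C))$. The normalizations of
two positive measures $m,m'$ differ by at most $2\|m-m'\|/\|m\|$. So the
supremum in (ii) is at most $4\osc_\rho w(x)/w(x)+4C'\rho\,\Theta_\rho(x)$.
\end{proof}

The last step is the essential one. A line segment will not do, since its image
under a diffeomorphism is not a segment. A Brownian bridge will not do either,
since a diffeomorphism changes its quadratic variation and so produces a
singular law. We let the shape of the noise vary randomly along the path.

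\begin{lemma}\label{lem.bridge}
There are constants $R,C_0,\delta_0>0$ and a Borel family of probability
measures $\beta_u$ on $C([0,1],\RR^q)$, defined for $|u|\le2$, with the
following properties.

(i) The measure $\beta_u$ is carried by paths in $B(0,R)$ from $0$ to $u$.

(ii) Let $\phi:B(0,R+1)\to\RR^q$ be a $C^2$ map with $\phi(0)=0$, $D\phi(0)=I$
and $\|D^2\phi\|_\infty\le\delta\le\delta_0$. If $|u|\le1$, then
$|\phi(u)|\le2$ and
\[
\|\phi_*\beta_u-\beta_{\phi(u)}\|\le C_0\delta .
\]
\end{lemma}

\begin{proof}
\emph{Construction.} Put $W=\RR^q\times M_q(\RR)$ and
\[
\sigma_j=(3/5)^j,\qquad\theta_j=\tfrac12(9/10)^j\qquad(j\ge0).
\]
List the dyadic rationals $\tau\in(0,1)$ in order of increasing denominator.
Given $u$ and a sequence $w_\tau=(U_\tau,V_\tau)$ in $W$, define points $X_t$
and matrices $A_t$ as follows. Start with $X_0=0$, $A_0=I$ and $X_1=u$. If
$\tau$ is the midpoint of a dyadic interval $[t,t']$ of length $2^{-j}$, put
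\begin{equation}\label{eq.mid}
X_\tau=\tfrac12(X_t+X_{t'})+\sigma_jA_tU_\tau,\qquad
A_\tau=A_t(I+\theta_jV_\tau).
\end{equation}
Fix a smooth function $\chi\ge0$ on $W$ with $\int\chi^2=1$, supported where
$|U|\le1$ and $\|V\|\le1$. Let the $w_\tau$ be independent with density
$\chi^2$.

Each $A_t$ is a product of factors $I+\theta_jV$ with distinct indices $j$.
Hence $\|A_t^{\pm1}\|\le\Lambda_0:=\prod_j(1-\theta_j)^{-1}<\infty$. By
induction on $j$,
\begin{equation}\label{eq.incr}
|X_t-X_{t'}|\le10\Lambda_0\sigma_j
\end{equation}
for every dyadic interval $[t,t']$ of length $2^{-j}$, because
$5\sigma_j+\sigma_j=10\sigma_{j+1}$. The polygonal interpolations of $X$ with
steps $2^{-j}$ and $2^{-j-1}$ differ by at most $\Lambda_0\sigma_j$. So $X$
extends to a continuous path in $B(0,R)$, where $R=3+3\Lambda_0$. We let
$\beta_u$ be its law. This gives (i).

\emph{The effect of $\phi$ on the noise.} In the rest of the proof, $C$ denotes
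constants that depend only on $q$ and $\chi$. Multiply $\phi-\mathrm{id}$ by a
fixed cut-off function equal to $1$ on $B(0,R)$. This does not change
$\phi_*\beta_u$ or $\phi(u)$. If $\delta_0$ is small, we may thus assume that
$\phi$ is defined on $\RR^q$, with $\|D^2\phi\|\le C\delta$ and
$\|D\phi-I\|\le1/2$. Then $\phi$ is a diffeomorphism of $\RR^q$, it satisfies
$|\phi(y)-\phi(y')|\ge|y-y'|/2$, and $|\phi(u)|\le2$.

Put $X'_t=\phi(X_t)$ and $A'_t=D\phi(X_t)A_t$. Then $X'_0=0$, $A'_0=I$ and
$X'_1=\phi(u)$. There is a unique sequence $w'_\tau=(U'_\tau,V'_\tau)$ for
which the primed variables satisfy \eqref{eq.mid}. The path $\phi\circ X$ is
obtained from $\phi(u)$ and $(w'_\tau)$ by the rule that defines
$\beta_{\phi(u)}$. So it is enough to show that the laws of the sequences
$(w'_\tau)$ and $(w_\tau)$ are within $C_0\delta$ of each other.

Fix $\tau$, with $t,t',j$ as above, and fix the terms that precede $w_\tau$.
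Write $\bar X=\frac12(X_t+X_{t'})$. Then $w'_\tau=\Psi(w_\tau)$, where
$\Psi(U,V)=(U',V')$ is given by
\begin{align*}
U'&=\sigma_j^{-1}(A'_t)^{-1}
\Bigl(\phi(\bar X+\sigma_jA_tU)-\tfrac12\bigl(\phi(X_t)+\phi(X_{t'})\bigr)\Bigr),\\
V'&=E(U)V+\theta_j^{-1}(E(U)-I),\\
E(U)&=(A'_t)^{-1}D\phi(\bar X+\sigma_jA_tU)A_t .
\end{align*}
The map $U\mapsto U'$ is a diffeomorphism of $\RR^q$ with derivative $E(U)$.
Hence $\Psi$ is a $C^1$ diffeomorphism of $W$, with Jacobian
$J=(\det E(U))^{q+1}$. From \eqref{eq.incr} and Taylor's formula we get
\begin{gather*}
\|E(U)^{\pm1}\|\le C,\qquad\|E(U)-I\|\le C\delta\sigma_j(1+|U|),\\
|U'(0)|\le C\delta\sigma_j,\qquad|U|\le C\,|U'(U)-U'(0)|.
\end{gather*}
Suppose that $w=(U,V)$ or $\Psi(w)$ lies in $\supp\chi$. These inequalities
give first $|U|\le C$ and then $\|V\|\le C$. It follows that
\[
|\Psi(w)-w|+|J(w)-1|\le C\delta\,\sigma_j/\theta_j=2C\delta\,(2/3)^j .
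\]
So the functions $\chi$ and $\tilde\chi=(\chi\circ\Psi)J^{1/2}$ vanish outside
a fixed bounded set and differ by at most $C\delta(2/3)^j$. Both are unit
vectors of $L^2(W)$, and $\tilde\chi^2dw=(\Psi^{-1})_*(\chi^2dw)$. Therefore
\begin{equation}\label{eq.step}
\operatorname{aff}\bigl(\Psi_*(\chi^2dw),\chi^2dw\bigr)
=\int\chi\tilde\chi=1-\tfrac12\|\chi-\tilde\chi\|_2^2
\ge1-C\delta^2(4/9)^j .
\end{equation}

\emph{Summation.} Since all the maps $\Psi$ are bijective, the terms preceding
$w'_\tau$ determine the terms preceding $w_\tau$, and conversely. So
$\Psi_*(\chi^2dw)$ is the conditional law of $w'_\tau$ given its predecessors.
The affinity between the laws of the first $n$ terms of the two sequences is
the integral of the product of the square roots of the conditional densities.
Integrate in the last variable first and use \eqref{eq.step} at each step.
There are $2^j$ intervals of length $2^{-j}$, so for small $\delta_0$ this
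affinity is at least
\[
\prod_{j\ge0}\bigl(1-C\delta^2(4/9)^j\bigr)^{2^j}
\ge1-C\delta^2\sum_{j\ge0}(8/9)^j=1-9C\delta^2 .
\]
By \eqref{eq.aff}, the laws of the first $n$ terms are within $C_0\delta$ of
each other, with $C_0$ independent of $n$. The distance between the laws of the
infinite sequences is the supremum of these distances.
\end{proof}

We now combine the last two steps. For $|(\rho A)^{-1}(y-x)|\le2$, let
$\beta_{x,A,y}$ be the image of $\beta_{(\rho A)^{-1}(y-x)}$ under the affine
map $v\mapsto x+\rho Av$. Whenever $k_{x,A}$ is defined, put
\[
m_{x,A}=\int\beta_{x,A,y}\,dk_{x,A}(y).
\]
This probability measure is carried by paths that start at $x$ and stay in
$B(x,R\rho\|A\|)$. The law of the endpoint is $k_{x,A}$, which is absolutely
continuous with respect to $\mu$.

Let $s$, $L$ and $\cA$ be as in Lemma~\ref{lem.end}. The map
\[
\phi(v)=(\rho Ds(x)A)^{-1}\bigl(s(x+\rho Av)-s(x)\bigr)
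\]
satisfies the hypotheses of Lemma~\ref{lem.bridge}(ii) with $\delta=O(\rho)$,
uniformly in $x\in L$ and $A\in\cA$. So $s_*\beta_{x,A,y}$ is within $C_1\rho$
of $\beta_{s(x),Ds(x)A,s(y)}$ for $y\in\supp k_{x,A}$, where $C_1$ depends only
on $s$, $L$ and $\cA$. Integrating in $y$, we obtain
\begin{equation}\label{eq.equiv}
\|s_*m_{x,A}-m_{s(x),Ds(x)A}\|\le C_1\rho+\|s_*k_{x,A}-k_{s(x),Ds(x)A}\|.
\end{equation}
This holds for small $\rho$ and for all $x\in L$ and $A\in\cA$ at which the
measures are defined.

\section{Main estimate}\label{sec.main}

Throughout this section we are in the \'etale case, and $\mu$ is a
quasi-invariant probability measure on $T$. Any $a\in B_c(\GR)$ can be written
as
\begin{equation}\label{eq.dec}
a=a_1+\dots+a_N,
\end{equation}
where $a_i\in B_c(\GR)$ vanishes outside a compact subset $K_i$ of a bisection
$S_i$. We denote by $s_i$ the diffeomorphism defined by $S_i$. We put
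$f_i(y)=a_i(S_iy)$ for $y\in d(S_i)$, and $f_i=0$ elsewhere. For
$\xi\in\ell^2(\GR_x)$,
\begin{equation}\label{eq.vector}
\langle\lambda_x(a_i)\xi,\xi\rangle
=\sum_g\xi(g)\overline{\xi(S_ig)}\,f_i(r(g)).
\end{equation}
Here and below, such sums run over the $g\in\GR_x$ with $r(g)\in d(S_i)$. If
$m$ is a measure on $C([0,1],T)$, let $s_i^*m$ be the image under $s_i^{-1}$ of
the restriction of $m$ to the paths in $r(S_i)$.

The next lemma moves a vector along random paths. It is the place where the
Hausdorff property is essential.

\begin{lemma}\label{lem.transfer}
Let $x\in T$. For each $g\in\GR_x$ let $m_g$ be a positive measure of mass at
most $1$ on $C([0,1],T)$. Assume that

(a) $m_g$ is carried by paths $c$ with $c(0)=r(g)$;

(b) the image of $m_g$ under $c\mapsto c(1)$ is absolutely continuous with
respect to $\mu$;

(c) for each $i$, $m_g$-almost every path with $f_i(c(1))\ne0$ lies in
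$d(S_i)$.

\noindent Put $J_i(g)=\int f_i(c(1))\,d\sqrt{m_g\,s_i^*m_{S_ig}}\,(c)$. Then
every finitely supported unit vector $\xi\in\ell^2(\GR_x)$ satisfies
\begin{equation}\label{eq.transfer}
\Bigl|\sum_{i=1}^N\sum_g\xi(g)\overline{\xi(S_ig)}\,J_i(g)\Bigr|\le\|a\|_\mu .
\end{equation}
\end{lemma}

\begin{proof}
A \emph{lift} of a path $c$ in $T$ is a continuous path $\gamma$ in $\GR$ with
$d\circ\gamma=c$. Since $d$ is a local homeomorphism and $\GR$ is Hausdorff,
two lifts that agree at one time are equal. Among the paths starting at $d(h)$,
those that have a lift starting at $h$ form an open set, and the lift depends
continuously on the path.

Let $\Omega$ be the space of pairs $z=(g,c)$ with $g\in\supp\xi$ and
$c(0)=r(g)$. Write $z\sim z'=(g',c')$ if $c$ has a lift $\gamma$ with
$\gamma(0)=g'g^{-1}$ and $r\circ\gamma=c'$. In that case put
$\alpha(z',z)=\gamma(1)$. Paths in $\GR$ can be multiplied and inverted
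pointwise. So $\sim$ is a Borel equivalence relation, and
\[
\alpha(z'',z')\alpha(z',z)=\alpha(z'',z).
\]
Each class contains at most one pair with a given first entry, so the classes
are finite and of bounded size.

Fix $z_0=(g_0,c_0)$. The map $z\mapsto\alpha(z,z_0)$ sends the class of $z_0$
into $\GR_{c_0(1)}$. It is injective, because two lifts of $c_0$ with the same
endpoint are equal. Hence the matrix $(a(\alpha(z',z)))$, indexed by this
class, is a compression of $\lambda_{c_0(1)}(a)$. For any function $\eta$ on
$\Omega$ we get
\begin{equation}\label{eq.class}
\Bigl|\sum_{z,z'\sim z_0}a(\alpha(z',z))\,\eta(z)\overline{\eta(z')}\Bigr|
\le\|\lambda_{c_0(1)}(a)\|\sum_{z\sim z_0}|\eta(z)|^2 .
\end{equation}

Let $m=\sum_{g\in\supp\xi}\delta_g\otimes m_g$, a measure on $\Omega$. Define a
finite measure $\tilde m\ge m$ by
\[
\int F\,d\tilde m=\int\sum_{z\sim z_0}F(z)\,dm(z_0).
\]
It is preserved by every partially defined Borel injection that keeps each
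point in its class. Take $\eta(g,c)=\xi(g)\,(dm/d\tilde m)(g,c)^{1/2}$, so that
$\int|\eta|^2d\tilde m\le1$. By (b), $\|\lambda_{c_0(1)}(a)\|\le\|a\|_\mu$ for
$m$-almost all $z_0$. Integrating \eqref{eq.class} with respect to $m$ gives
\begin{equation}\label{eq.form}
\Bigl|\int\sum_{z'\sim z}a(\alpha(z',z))\,\eta(z)\overline{\eta(z')}\,
d\tilde m(z)\Bigr|\le\|a\|_\mu .
\end{equation}

It remains to identify the contribution of $a_i$ to this integral. If $z=(g,c)$
is such that $c$ lies in $d(S_i)$ and $S_ig\in\supp\xi$, put
$\tau_iz=(S_ig,s_i\circ c)$. The lift $t\mapsto S_ic(t)$ shows that
$\tau_iz\sim z$ and $a_i(\alpha(\tau_iz,z))=f_i(c(1))$. Conversely, suppose that
$\eta(z)\ne0$ and $a_i(\alpha(z',z))\ne0$. Then the corresponding lift $\gamma$
ends at $S_ic(1)$, and $f_i(c(1))\neq0$. Outside an $\tilde m$-null set, (c)
implies that $c$ lies in $d(S_i)$. Uniqueness of lifts then gives
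$\gamma(t)=S_ic(t)$, and so $z'=\tau_iz$. The contribution of $a_i$ is therefore
\[
\int_{\operatorname{dom}\tau_i}f_i(c(1))\,\eta(z)\overline{\eta(\tau_iz)}\,
d\tilde m(z).
\]
Since $\tau_i$ preserves $\tilde m$, the function $(dm/d\tilde m)\circ\tau_i$
is, on the pairs with first entry $g$, the density of
$\delta_g\otimes s_i^*m_{S_ig}$. So the last integral equals
$\sum_g\xi(g)\overline{\xi(S_ig)}J_i(g)$, and \eqref{eq.form} becomes
\eqref{eq.transfer}.
\end{proof}

\begin{theorem}\label{thm.main}
Let $\GR$ be a Hausdorff \'etale Lie groupoid over an open set
$T\subset\RR^q$, and let $\mu$ be a quasi-invariant probability measure on $T$.
If $\omega$ is a state of $C^*_r(\GR)$ with $\nu_\omega\ll\mu$, then
\[
|\omega(a)|\le\|a\|_\mu\qquad\text{for all }a\in B_c(\GR).
\]
\end{theorem}

\begin{proof}
Decompose $a$ as in \eqref{eq.dec}. We may assume that $|a_i|\le1$. Let
$L_i\subset d(S_i)$ be a compact neighborhood of $d(K_i)$, and let $\eps>0$. By
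Lusin's theorem there are continuous functions $f'_i$ supported in $L_i$, with
$|f'_i|\le1$, such that
\begin{equation}\label{eq.lusin}
\nu_\omega\{f_i\ne f'_i\}<\eps,\qquad|\omega(a_i)-\omega(a'_i)|<\eps .
\end{equation}
Here $a'_i\in C_c(S_i)$ is defined by $a'_i(S_iy)=f'_i(y)$. Put
$a'=\sum_ia'_i$.

\emph{Choice of the scale.} Apply Lemma~\ref{lem.frames} to $\eps$ and to
\[
Q=\{I\}\cup\{Ds_i(y):\ y\in L_i,\ 1\le i\le N\}.
\]
We obtain $\cA$ and $(p_h)$. Let $\Lambda$ be the maximum of $\|A\|$ on $Q\cA$.
Let $T_\rho$ be the open set of points $y$ such that the closed ball of radius
$R\Lambda\rho$ around $y$ lies in $T$ and $k_{y,A}$ is defined for all
$A\in Q\cA$. Every point of $T\cap\supp\mu$ lies in $T_\rho$ for all small
$\rho$. Let $O_\rho$ be the set of $y\in T_\rho$ that satisfy the following two
conditions for all $i$ and all $A\in\cA$:
\begin{gather}
\int|f_i-f'_i(y)|\,dk_{y,A}<\eps;\label{eq.good1}\\
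\text{if $y\in L_i$, then $s_i(y)\in T_\rho$ and }
\|(s_i)_*k_{y,A}-k_{s_i(y),Ds_i(y)A}\|<\eps .\label{eq.good2}
\end{gather}
For small $\rho$ this set is \emph{open}, because $k_{y,A}$ is norm continuous,
$f'_i$ is continuous, and $\cA$ and $L_i$ are compact. Convergence in
$\mu$-measure implies convergence in $\nu_\omega$-measure. So
Lemma~\ref{lem.end} and \eqref{eq.lusin} show that, for small $\rho$,
\begin{equation}\label{eq.large}
\nu_\omega(T\setminus O_\rho)<(N+1)\eps .
\end{equation}
Fix such a $\rho$ and write $O=O_\rho$. We also take $\rho$ so small that
\eqref{eq.equiv} applies to each $(s_i,L_i,\cA)$ with $C_1\rho<\eps$, and that
$2R\Lambda\rho$ is less than all the distances
$\dist(d(K_i),\RR^q\setminus L_i)$ and $\dist(L_i,\RR^q\setminus d(S_i))$.

\emph{Vector states.} Let $x\in T$ be arbitrary, and let
$\xi\in\ell^2(\GR_x)$ be a finitely supported unit vector. For $g\in\GR_x$
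define
\[
m_g=\int m_{r(g),A}\,dp_{Dg}(A)\quad\text{if }r(g)\in T_\rho,
\qquad m_g=0\quad\text{otherwise}.
\]
Conditions (a) and (b) of Lemma~\ref{lem.transfer} hold. The paths involved
have diameter at most $2R\Lambda\rho$, so those that end in $d(K_i)$ lie in
$L_i$. This gives (c).

We compare $J_i(g)$ with $f'_i(y)$, where $y=r(g)$. Both have modulus at most
$1$, and both vanish if $y\notin L_i$. Suppose that $y\in L_i\cap O$, and put
$u=Ds_i(y)$. By \eqref{eq.equiv} and \eqref{eq.good2}, the measure
$(s_i)_*m_g$ is within $2\eps$ of
\[
\int m_{s_i(y),uA}\,dp_{Dg}(A)=\int m_{s_i(y),A}\,d(u_*p_{Dg})(A).
\]
Since $u\,Dg=D(S_ig)$, Lemma~\ref{lem.frames} shows that this is within $\eps$
of $m_{S_ig}$. Hence $\|m_g-s_i^*m_{S_ig}\|\le3\eps$. With \eqref{eq.aff} and
\eqref{eq.good1} we get
\[
|J_i(g)-f'_i(y)|\le3\eps+\int|f_i(c(1))-f'_i(y)|\,dm_g(c)\le4\eps .
\]
Thus $|J_i(g)-f'_i(r(g))|$ is at most $4\eps$ if $r(g)\in O$, and at most $2$
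in any case.

Let $\omega'$ be the vector state defined by $\xi$, and put
\[
t=\nu_{\omega'}(T\setminus O)=\sum_{r(g)\notin O}|\xi(g)|^2 .
\]
The map $g\mapsto S_ig$ is injective. So \eqref{eq.vector} for $a'_i$,
Lemma~\ref{lem.transfer} and the Cauchy--Schwarz inequality give
$|\omega'(a')|\le\|a\|_\mu+N(4\eps+2\sqrt t)$. As
$2\sqrt t\le\sqrt\eps+t/\sqrt\eps$, we conclude that
\begin{equation}\label{eq.states}
|\omega'(a')|\le\|a\|_\mu
+N\bigl(4\eps+\sqrt\eps+\eps^{-1/2}\,\nu_{\omega'}(T\setminus O)\bigr).
\end{equation}

\emph{Passage to the limit.} The states $\omega'$ that satisfy
\eqref{eq.states} form a convex set. This set is weak-$*$ closed in the state
space. Indeed, $a'\in C_c(\GR)$, and
$\omega'\mapsto\nu_{\omega'}(T\setminus O)=1-\nu_{\omega'}(O)$ is upper
semicontinuous because $O$ is open. The representation $\bigoplus_x\lambda_x$
is faithful, so convex combinations of the vector states considered above are
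dense in the state space \cite[\S3.4]{Di}. Therefore \eqref{eq.states} holds
for $\omega$. By \eqref{eq.lusin} and \eqref{eq.large},
\[
|\omega(a)|\le\|a\|_\mu+N\bigl(5\eps+(N+2)\sqrt\eps\bigr).
\]
Since $N$ does not depend on $\eps$, the theorem follows.
\end{proof}

{\bf Remark.} The proof uses only that the maps $s$ are of class $C^2$. It
requires no compactness of $T$, no finite generation of $\GR$, and no
regularity of $\mu$.

\section{Ideals and amenability}\label{sec.ideals}

We first apply Theorem~\ref{thm.main} to continuous functions.

\begin{theorem}\label{thm.exact}
Let $\GR$ be a Hausdorff foliation groupoid, let $F$ be a closed invariant set
of units, and let $U$ be its complement.

(i) The sequence $0\to C^*_r(\GR_U)\to C^*_r(\GR)\to C^*_r(\GR_F)\to0$ is
exact.

(ii) Every primitive ideal of $C^*_r(\GR)$ that contains $I(U)$ contains
$\ker\lambda_x$ for some $x\in F$. In particular, $\GR$ has Exel's property.

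(iii) If $F$ is not empty, then for every $b\in C^*_r(\GR)$
\[
\dist(b,I(U))=\max_{x\in F}\|\lambda_x(b)\|,
\]
and the maximum is attained.
\end{theorem}

\begin{proof}
For (i) and (ii) we may assume that we are in the \'etale case.

(i) Let $\omega$ be a state that vanishes on $I(U)$. Then $\nu_\omega(U)=0$.
Cover $\GR$ by bisections $S_0=T,S_1,S_2,\dots$, and let $\mu$ be the
normalization of $\sum_n2^{-n}(s_n)_*(\nu_\omega|_{d(S_n)})$. A Borel set is
$\mu$-null exactly when its saturation is $\nu_\omega$-null. So $\mu$ is
quasi-invariant, $\nu_\omega\ll\mu$, and $\mu(U)=0$. By Theorem~\ref{thm.main},
\[
|\omega(b)|\le\sup_{x\in F}\|\lambda_x(b)\|
\]
for $b\in C_c(\GR)$, and by continuity for all $b\in C^*_r(\GR)$. Thus every
state that vanishes on $I(U)$ vanishes on $\bigcap_{x\in F}\ker\lambda_x$. This
proves \eqref{eq.ideal}.

(ii) Let $\mathfrak p\supset I(U)$ be primitive. Write
$\mathfrak p\cap C_0(T)=C_0(U')$. The set $U'$ is open and invariant, it
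contains $U$, and $I(U')\subset\mathfrak p$. Its complement $F'$ is not empty.
If two open invariant sets $U_1,U_2$ meet $F'$, then neither $I(U_1)$ nor
$I(U_2)$ is contained in the prime ideal $\mathfrak p$. Since
$I(U_1)I(U_2)\subset I(U_1\cap U_2)$, the set $U_1\cap U_2$ also meets $F'$. So
the saturation of any nonempty open subset of $F'$ is dense in $F'$. By Baire's
theorem, some $x\in F'\subset F$ has a dense orbit in $F'$. By
\eqref{eq.closure} and (i), $\ker\lambda_x=I(U')\subset\mathfrak p$.

(iii) The norm of $b$ in $C^*_r(\GR)/I(U)$ is attained in some irreducible
representation. By (ii) it is at most $\|\lambda_x(b)\|$ for some $x\in F$. The
reverse inequality holds for every $x\in F$.
\end{proof}

Fack and Skandalis \cite{FS} showed that the reduced algebra of a foliation
with Hausdorff holonomy groupoid is simple exactly when the foliation is
minimal. Under an amenability hypothesis, Renault \cite{Re} described all
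ideals in the essentially principal case. For foliations that hypothesis can
now be dropped.

\begin{corollary}\label{cor.ideals}
Let $\GR$ be a Hausdorff foliation groupoid. Assume that the units with trivial
isotropy are dense in every closed invariant set. Then $U\mapsto I(U)$ is a
bijection from the open invariant sets onto the closed ideals of $C^*_r(\GR)$.
This applies to every smooth foliation without holonomy.
\end{corollary}

\begin{proof}
Pass to the \'etale case. The map is injective because
$I(U)\cap C_0(T)=C_0(U)$. Given a closed ideal $J$, write
$J\cap C_0(T)=C_0(U)$ and $F=T\setminus U$. By Theorem~\ref{thm.exact}(i),
$J/I(U)$ is an ideal of $C^*_r(\GR_F)$. It meets $C_0(F)$ only in $0$. In the
reduced algebra of a Hausdorff \'etale groupoid whose units with trivial
isotropy are dense, such an ideal is zero (see \cite{Si}). So $J=I(U)$.
Finally, the holonomy groupoid of a foliation without holonomy injects
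continuously into $M\times M$, and hence is Hausdorff.
\end{proof}

We now use Theorem~\ref{thm.main} for Borel functions. In the \'etale case, a
quasi-invariant measure $\mu$ defines the \emph{trivial representation} of
$\GR$ on $L^2(T,\mu)$:
\[
(\pi_\mu(a)v)(y)=\sum_{g\in\GR^y}a(g)\,\Delta(g)^{-1/2}\,v(d(g)).
\]
It is a $*$-representation of $B_c(\GR)$ and of $C^*(\GR)$. The constant
function $1$ gives the state
\[
\omega_\mu(a)=\int a\,\Delta^{1/2}\,d\mu_\GR ,
\]
whose restriction to $C_0(T)$ is $\mu$.

\begin{proposition}\label{prop.amen}
In the \'etale case, if $\omega_\mu$ factors through $C^*_r(\GR)$, then
$(\GR,\mu)$ is amenable.
\end{proposition}

\begin{proof}
The algebra $B_c(\GR)$ acts on
$L^2(\GR,\mu_\GR)=\int^\oplus\ell^2(\GR_y)\,d\mu(y)$ with operator norm
$\|\cdot\|_\mu$. By Theorem~\ref{thm.main}, $\omega_\mu$ extends to a state of
the norm closure of this algebra of operators. So $\omega_\mu$ is a limit,
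pointwise on $B_c(\GR)$, of convex combinations of vector states.

Such a combination is given by a unit vector
$\xi\in L^2(\GR,\mu_\GR;\ell^2)$. Put $\zeta=\Delta^{-1/2}\xi$. Using
$\mu_\GR=\Delta^{-1}\mu_\GR^{-1}$ and the multiplicativity of $\Delta$, we can
write the combination as $a\mapsto\int au\,d\mu_\GR$, where
\[
u(g)=\Delta(g)^{1/2}\sum_{h\in\GR^{d(g)}}\langle\zeta(h),\zeta(gh)\rangle .
\]
These functions $u$ form a convex subset of the Fr\'echet space
$L^1_{\mathrm{loc}}(\GR,\mu_\GR)$. The continuous linear functionals on that
space are given by the elements of $B_c(\GR)$. So $\Delta^{1/2}$ lies in the
weak closure of the convex set, and hence in its closure. Passing to a
subsequence, we find functions $\zeta_n$ such that
\[
\sum_{h\in\GR^{d(g)}}\langle\zeta_n(h),\zeta_n(gh)\rangle\longrightarrow1
\quad\text{for $\mu_\GR$-almost all }g .
\]
On the units this says that $\sum_{h\in\GR^y}|\zeta_n(h)|^2\to1$ for almost all
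$y$. Therefore $\sum_{h\in\GR^{d(g)}}|\zeta_n(gh)-\zeta_n(h)|^2\to0$ for almost
all $g$. Let $f_n$ be $|\zeta_n|^2$, normalized on each fiber $\GR^y$; on a
fiber where $\zeta_n$ vanishes, take the point mass at $y$. By the
Cauchy--Schwarz inequality, the $f_n$ satisfy \eqref{eq.reiter}.
\end{proof}

\begin{theorem}\label{thm.amen}
A Hausdorff foliation groupoid $\GR$ is amenable if and only if the canonical
map $C^*(\GR)\to C^*_r(\GR)$ is an isomorphism.
\end{theorem}

\begin{proof}
Pass to the \'etale case. If the map is an isomorphism, then $(\GR,\mu)$ is
amenable for every quasi-invariant $\mu$, by Proposition~\ref{prop.amen}. Both
implications now follow from the results of \cite{ADR} recalled in
Section~\ref{sec.prelim}.
\end{proof}

\section{Elliptic operators}\label{sec.elliptic}

In this section $\GR$ is a Hausdorff foliation groupoid over a compact manifold
$M$, and $E\to M$ is a Hermitian vector bundle. Let $P\in\Psi^m(\GR;E)$ be an
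elliptic operator of order $m>0$ in the calculus of \cite{NWX}. We write $P_x$
for the closure in $L^2(\GR_x;r^*E)$ of the corresponding member of the family.
For a foliation, $\GR_x$ is the holonomy cover of the leaf through $x$. For a
closed invariant set $F$ put
\[
\Sp_F(P)=\bigcup_{x\in F}\Sp(P_x).
\]

Embed $E$ in a trivial bundle of rank $n$. We use the following facts from
\cite{Va}. There are elements $b,b'\in M_n(C^*_r(\GR))$ such that
\[
\lambda_x(b)=(1+P_x^*P_x)^{-1},\qquad\lambda_x(b')=(1+P_xP_x^*)^{-1}
\]
for all $x$, the operators being extended by zero on the complement of $E$. If
$P$ is formally self-adjoint, then each $P_x$ is self-adjoint, and for
$f\in C_0(\RR)$ there is $f(P)\in M_n(C^*_r(\GR))$ with
$\lambda_x(f(P))=f(P_x)$.

The algebra $M_n(C^*_r(\GR))$ is the reduced algebra of the product of $\GR$
with the pair groupoid on $n$ points. So Theorem~\ref{thm.exact} applies to it.
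We keep the notation $I(U)$ for its ideals, and write
$\|c\|_F=\max_{x\in F}\|\lambda_x(c)\|$, with $\|c\|_\emptyset=0$.

\begin{theorem}\label{thm.elliptic}
(i) If $F$ is closed and invariant and $P_x$ is invertible for each $x\in F$,
then $\sup_{x\in F}\|P_x^{-1}\|<\infty$. For every closed invariant $F$, the
set $\Sp_F(P)$ is closed.

(ii) Suppose that $x$ has trivial isotropy and that its orbit $L$ is an
embedded submanifold. Put $F=\overline L\setminus L$. Then $P_x$ is Fredholm if
and only if $P_y$ is invertible for every $y\in F$. Hence the essential
spectrum of $P_x$ is $\Sp_F(P)$.

(iii) Suppose that $P$ is formally self-adjoint. If nonempty closed invariant
sets $F_k$ converge to $F$ in the Hausdorff distance, then for every $t\in\RR$
\[
\dist(t,\Sp_{F_k}(P))\longrightarrow\dist(t,\Sp_F(P)).
\]
\end{theorem}

\begin{proof}
(i) The operator $P_x$ is invertible exactly when $\lambda_x(b)$ and
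$\lambda_x(b')$ have norm less than $1$. In that case
$\|P_x^{-1}\|^{-2}=\|\lambda_x(b)\|^{-1}-1$. If this holds for all $x\in F$,
then $\|b\|_F<1$, because the maximum is attained. This gives the uniform
bound. Applying it to $P-z$ shows that the complement of $\Sp_F(P)$ is open.

(ii) The set $F$ is closed and invariant. Let $U$ be its complement. The orbit
$L$ is closed in $U$, and the restriction of $\GR$ to $L$ is the pair groupoid
$L\times L$. So $\lambda_x(I(U))$ is the algebra of compact operators. By
\eqref{eq.closure} and Theorem~\ref{thm.exact}(i), $\ker\lambda_x\subset I(U)$.
Hence $\lambda_x$ embeds the quotient by $I(U)$ in the Calkin algebra. By
Theorem~\ref{thm.exact}(iii), the essential norm of $\lambda_x(c)$ is
$\|c\|_F$ for every $c$. Now $P_x$ is Fredholm exactly when $\lambda_x(b)$ and
$\lambda_x(b')$ have essential norm less than $1$. This means that $\|b\|_F<1$
and $\|b'\|_F<1$, that is, that $P_y$ is invertible for all $y\in F$.

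(iii) The limit $F$ is invariant because $d$ is open. We claim that
$\|c\|_{F_k}\to\|c\|_F$ for every $c$. Lower semicontinuity of
$\|\lambda_x(c)\|$ gives $\liminf\|c\|_{F_k}\ge\|c\|_F$. Given $\eps>0$,
Theorem~\ref{thm.exact}(iii) provides a continuous $a$, with compact support in
$d^{-1}(M\setminus F)$, such that $\|c-a\|<\|c\|_F+\eps$. For large $k$ the
invariant set $F_k$ is disjoint from $d(\supp a)$. Then $\|a\|_{F_k}=0$ and
$\|c\|_{F_k}<\|c\|_F+\eps$. This proves the claim. Apply it to $c=f(P)$ with
$f(s)=(1+|s-t|)^{-1}$.
\end{proof}

The volumes of the compact leaves of a foliation need not be bounded \cite{Su}.
The next result shows that such leaves cannot form a family of expanders when
their holonomy is trivial.

\begin{corollary}\label{cor.leaves}
Consider a foliation of a closed Riemannian manifold, with Hausdorff holonomy
groupoid $\GR$. Let $\GR_{x_k}$ be compact holonomy covers of leaves, with
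volumes tending to infinity. Then for each $l$, the $l$-th eigenvalue of the
Laplacian of $\GR_{x_k}$ tends to $0$.
\end{corollary}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. So we
may assume that the leaves through the $x_k$ converge to a closed invariant set
$F$. Let $P$ be the leafwise Laplacian. By Theorem~\ref{thm.elliptic}(i) and
(iii), $0\in\Sp(P_y)$ for some $y\in F$. After moving each $x_k$ in its leaf we
have $x_k\to y$. Since $d$ is a submersion of a Hausdorff manifold, any compact
domain in $\GR_y$ embeds in $\GR_{x_k}$ for large $k$, and the embeddings become
arbitrarily close to isometric.

If $\GR_y$ were compact, these embeddings would be onto and the volumes would
be bounded. So $\GR_y$ is a connected noncompact manifold of bounded geometry.
It has infinite volume, and $0$ is not an eigenvalue of $P_y$. Thus $0$ is in
the essential spectrum. For each $\eps>0$ there is therefore an
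$(l+1)$-dimensional subspace of $C_c^\infty(\GR_y)$ on which the Rayleigh
quotient is less than $\eps$. Transplant it to $\GR_{x_k}$ and apply the
min-max principle.
\end{proof}

\section{Examples}

\begin{example}
The holonomy groupoid of a foliation is Hausdorff if the foliation is real
analytic, or Riemannian, or without holonomy. Our results apply to all these
foliations, in any codimension and whatever the growth of the leaves. For each
closed saturated set, \eqref{eq.seq} induces a six-term exact sequence in
$K$-theory. In particular,
\[
K_0(C^*_r(\GR_U))\longrightarrow K_0(C^*_r(\GR))\longrightarrow
K_0(C^*_r(\GR_F))
\]
is exact. The failure of exactness of this sequence is the obstruction to the
Baum--Connes conjecture used in \cite{HLS}. The foliations constructed there
show that Theorem~\ref{thm.exact}(i) is false without the Hausdorff hypothesis.
\end{example}

\begin{example}
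Let a countable group $\Gamma$ act smoothly on a manifold $M$. The action need
not be faithful, and $\Gamma$ need not be exact. The transformation groupoid is
a Hausdorff foliation groupoid. So for each closed invariant set $F$ the
sequence
\[
0\to C_0(M\setminus F)\rtimes_r\Gamma\to C_0(M)\rtimes_r\Gamma\to
C_0(F)\rtimes_r\Gamma\to0
\]
is exact. Moreover $C_0(M)\rtimes\Gamma=C_0(M)\rtimes_r\Gamma$ if and only if
the action is amenable. For actions of Gromov's non-exact groups on general
compact spaces, the sequence can fail to be exact \cite{HLS}.
\end{example}

\begin{example}
The Hausdorff \'etale groupoids of \cite{AFS,HLS,Wi} have totally disconnected
unit spaces. They show that Theorems \ref{thm.exact}(i) and \ref{thm.amen} fail
if the unit space is not required to be a manifold. Inner exactness passes to
restrictions to closed invariant sets. So Theorem~\ref{thm.exact} is also an
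obstruction to smooth embeddings: a groupoid that is not inner exact is never
the restriction of a Hausdorff foliation groupoid to a closed invariant set.
\end{example}

\begin{example}
Discreteness of the isotropy is also needed in Theorem~\ref{thm.exact}(i). The
following example is of the kind used in \cite{HLS}, and we claim no novelty
for it. Let $\Gamma$ be a nonabelian free subgroup of
$K=\operatorname{SU}(2)$ on two generators, and let $\mathfrak k$ be the Lie
algebra of $K$. The deformation to the normal cone
\[
\GR=\bigl(K\times(\RR\setminus\{0\})\bigr)\sqcup
\bigl((\mathfrak k\rtimes\Gamma)\times\{0\}\bigr),
\]
with the charts $(v,\gamma,t)\mapsto(\exp(tv)\gamma,t)$ near $t=0$, is a
Hausdorff bundle of Lie groups over $\RR$. The integral of $a\in C_c(\GR)$ over
the fiber at $t$ is continuous in $t$. For $t\ne0$ it is bounded by the reduced
norm of $a$, since $K$ is compact. So the same bound holds at $t=0$. We obtain
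a character of $C^*_r(\GR)$ that vanishes on $I(\RR\setminus\{0\})$. It does not
factor through $C^*_r(\mathfrak k\rtimes\Gamma)$, because that group is not
amenable.
\end{example}

\end{document}
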